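\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CAT}{\mathrm{CAT}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\qeds}{\qed\par\medskip}
\newcounter{thm}[section]
\renewcommand{\thethm}{\thesection.\arabic{thm}}
\newenvironment{thm}[1]{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm. #1.}\itshape}{\par\medskip}

\begin{document}

\title{Braid spaces with infinitely many strings are CAT(0)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A measure on a Riemannian surface defines an $L^2$ length metric on the universal cover of its group of compactly supported diffeomorphisms.
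We prove that the completion of this metric is CAT(0) if and only if the surface has nonpositive curvature.
For $n$ unit atoms in the plane, the completion is the braid space, for which Panov and Petrunin proved the absence of geodesic loops.
We also extend their convex length functions to nonsimple curves and obtain an analogue for the Dirichlet energy.
\end{abstract}

Dmitri Panov and Anton Petrunin \cite{PP26} proved that braid spaces have no geodesic loops.
This note strengthens both the conclusion and the scope of their theorem.
The conclusion becomes the $\CAT(0)$ property, and $n$ equal strings in the plane become an arbitrary measure of strings on an arbitrary nonpositively curved surface.

Let $S$ be a connected smooth Riemannian surface without boundary; it need not be complete or orientable.
Let $\mu$ be a nonzero Borel measure on $S$ that is finite on compact sets.
Denote by $\CD(S)$ the group of smooth isotopies of $S$ starting at the identity, taken up to homotopy with fixed ends; all isotopies and homotopies have compact support.
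An element of $\CD(S)$ acts on $S$ by its final diffeomorphism.
Define the length of a piecewise smooth path $h_s$ in $\CD(S)$ as
\[\int_0^1\Bigl(\int_S|\partial_s h_s(x)|^2\,d\mu(x)\Bigr)^{1/2}ds,\]
and let $d_\mu$ be the resulting length pseudometric.
Identify points at zero distance and pass to the completion.
We call the result the \emph{braid space} of $(S,\mu)$ and denote it by $\CB(S,\mu)$.
Every point of $S$ traces a string, and $\mu$ gives the masses of the strings.

\begin{thm}{Surface theorem}\label{thm:surface}
$\CB(S,\mu)$ is $\CAT(0)$ if and only if the Gauss curvature of $S$ is nonpositive.
\end{thm}

In particular, if the curvature is nonpositive, then any two points of $\CB(S,\mu)$ are joined by exactly one local geodesic, so there are neither loops nor digons.
This applies, for example, to the diffeomorphisms of any planar domain, or of a hyperbolic surface, with the area measure.

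If $S=\CC$ and $\mu$ consists of $n$ unit atoms, then $\CB(S,\mu)$ is the space $\CB^n$ of \cite{PP26}; that is, the completed universal cover of the complement in $\CC^n$ of the hyperplanes $z_i=z_j$.
The statement that $\CB^n$ is $\CAT(0)$ is the conjecture discussed in \cite{PP26}.
It belongs to a chain of conjectures by Ruth Charney and Michael Davis \cite{CD95}, Daniel Allcock \cite{allcock}, and Panov and Petrunin \cite{PP16}.
It is proved for $n\le 3$ in \cite{CD93,PP16}, and Charney \cite{charney} treated the real part of $\CB^4$; see also the discussion in \cite{HH}.
When $\mu$ is the area, our metric is the $L^2$ metric of David Ebin and Jerrold Marsden \cite{EM}.
Its formal curvature has the sign of the curvature of $S$, but the metric is incomplete, and the formal calculation says nothing about collisions of strings.
Viewing a two-dimensional flow as a braid is familiar from the work of Alexander Shnirelman on incompressible fluids \cite{shnirelman}.

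We reduce the surface theorem to finitely many strings in the plane, with the unequal masses introduced in the postscript of \cite{PP26}.

\begin{thm}{Planar theorem}\label{thm:planar}
$\CB(\CC,\mu)$ is $\CAT(0)$ for every measure $\mu$ with finite support.
\end{thm}

In the proof we deform the Euclidean metric through the flat cone metrics of the Lauricella system \cite{DM,thurston,CHL,dBP}.
An integral formula shows that this deformation can be followed by a flow that preserves the distance to the tip, increases no length, and in the limit collapses the link.
Two local geodesics with common ends then become homotopic through paths too short to reach the tip, and this property can be carried back to the start.
Short homotopies come from Brian Bowditch \cite{bowditch}.
The idea of following them while parameters change is proposed in \cite{PP26}, where the parameters are the masses.

Suppose $\mu$ consists of $n$ atoms, called \emph{punctures}.
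Choose a free homotopy class of closed curves in their complement, and carry it along with the punctures.
The infimum of lengths in this class is a function on $\CD(S)$.
Its lower semicontinuous envelope on $\CB(S,\mu)$ is called a \emph{pull-tight function}.

\begin{thm}{Convexity theorem}\label{thm:convex}
Let $S$ be complete and nonpositively curved.

(a) If $\mu$ has finite support, then the pull-tight function of every closed curve, simple or not, is convex.

(b) If $S$ is closed and oriented and $\mu$ is its area, then the Dirichlet energy $h\mapsto\int|dh|^2d\mu$ extends to a lower semicontinuous convex function $\CB(S,\mu)\to[0,\infty]$.
\end{thm}

For simple curves in the plane, part (a) is proved in \cite{PP26}, following an idea of Ian Agol \cite{agol}.
We derive both parts from the convexity of displacement functions.

\section{Surface theorem}

We use the $\CAT(0)$ four-point condition.
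It passes to pointwise limits of pseudometrics and to completions, and a complete length space is $\CAT(0)$ if and only if it satisfies this condition \cite[II.1.11, II.3.9]{BH}.

\parbf{Proof of \ref{thm:surface} modulo \ref{thm:planar}.}
Until the last step, assume that the metric $\sigma$ of $S$ has nonpositive curvature.
In particular, the universal cover of $S$ is diffeomorphic to the plane.

\parit{Finitely many strings.}
Let $\mu=\mu_1\delta_{x_1}+\dots+\mu_n\delta_{x_n}$.
Equip $S^n$ with the metric $\mu_1\sigma\oplus\dots\oplus\mu_n\sigma$, and let $W^n(S)\subset S^n$ be the set of arrays of distinct points.
By isotopy extension, evaluation at $x_1,\dots,x_n$ has the homotopy lifting property.
Hence paths in the universal cover $\tilde W^n(S)$ lift to $\CD(S)$, and the fibers of $\CD(S)\to\tilde W^n(S)$ are path-connected.
Paths in a fiber have zero length.
Therefore $\CB(S,\mu)$ is the completion of $\tilde W^n(S)$.

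Suppose $S$ is complete.
We use the following result \cite[Theorem 1.3 and Lemma 5.2]{allcock}.
\emph{Let $M$ be a complete connected Riemannian manifold of nonpositive curvature, and let $\Delta\subset M$ be locally a finite union of totally geodesic submanifolds of codimension $2$.
Suppose that for each $x$ the space $T_xM\setminus T_x\Delta$ is aspherical, its fundamental group injects into $\pi_1(M\setminus\Delta)$, and its completed universal cover is $\CAT(0)$.
Then the completed universal cover of $M\setminus\Delta$ is $\CAT(0)$.}

Take $M=S^n$ and $\Delta=S^n\setminus W^n(S)$.
The diagonals are totally geodesic, since the connection does not depend on the masses.
A point $x\in S^n$ divides the punctures into \emph{clusters} of coinciding ones, and $T_xM\setminus T_x\Delta$ is the product of their planar configuration spaces.
It is aspherical \cite{FN}, and its completed universal cover is $\CAT(0)$ by \ref{thm:planar}.
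To check injectivity, forget all clusters but one.
If a pure braid in a small disc is null-homotopic in $S$, then the homotopy lifts to the universal cover of $S$; since this cover is a plane, the braid is trivial.
Thus $\CB(S,\mu)$ is $\CAT(0)$.

\parit{Incomplete surfaces.}
By uniformization, $\sigma$ is conformal to a complete metric $\sigma'$ of constant nonpositive curvature.
A sum of functions with subharmonic logarithms has a subharmonic logarithm.
So $\sigma+\eps\sigma'$ is complete and nonpositively curved.
As $\eps\to0$, the corresponding pseudometrics on $\CD(S)$ decrease to $d_\mu$, and the four-point condition follows.

\parit{Discrete measures.}
Suppose that $\mu$ is supported on a closed discrete set.
Exhaust $S$ by relatively compact connected open sets $S_k$; each contains finitely many atoms.
Any four isotopies are supported in $S_k$ for large $k$.
Since all paths and homotopies have compact support, their distances in $\CD(S_k)$ decrease to their distances in $\CD(S)$.
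It remains to apply the previous step to $S_k$.

\parit{Arbitrary measures.}
Fix four elements of $\CD(S)$, a bound $L$ for the norms of their differentials, and $\eps>0$.
We will find a discrete measure $\mu'$ such that
\begin{equation}\label{eq:sample}
d_\mu(a,b)-2L\eps\le d_{\mu'}(a,b)\le d_\mu(a,b)+\eps
\end{equation}
for any two of these elements $a,b$.
This gives the four-point condition for $d_\mu$.

The edges of a randomly perturbed smooth triangulation miss any given point almost surely.
By Fubini's theorem, $S$ has a triangulation whose edges have measure zero.
Cut each triangle, along generic lines in its affine coordinates, into finitely many small open convex cells $T$, which together have full measure.
Let $\rho_T$ be the supremum of the speeds of affine paths $[0,1]\to T$.
We may assume that $\sum\mu(T)\rho_T^2<\eps^2$.
Choose $x_T\in T$ and set $\mu'=\sum\mu(T)\delta_{x_T}$.

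The length of a fixed path with respect to $\mu'$ tends to its length with respect to $\mu$ as the cells get smaller.
Choosing six almost shortest paths first and the cells afterwards, we get the second inequality in \eqref{eq:sample}.

Now let $h_s$ be any path from $a$ to $b$.
Its support meets finitely many cells.
Choose diffeomorphisms $c_k$, compactly supported in these cells, that preserve each ray from $x_T$ and converge to $x_T$ pointwise on each such cell $T$.
Affine interpolation along the rays is an isotopy from the identity to $c_k$ of length at most $\eps$.
Thus $c_k\in\CD(S)$, and
\[d_\mu(a,ac_k)\le L\eps,\qquad d_\mu(b,bc_k)\le L\eps.\]
The path $h_sc_k$ joins $ac_k$ to $bc_k$.
By dominated convergence, its length with respect to $\mu$ tends to the length of $h_s$ with respect to $\mu'$.
The first inequality in \eqref{eq:sample} follows.

\parit{Converse.}
Suppose $\CB(S,\mu)$ is $\CAT(0)$, and let $D\subset S$ be a small open convex disc with center $o$.
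Choose $a\in\CD(S)$ such that $m=\mu(a^{-1}D)>0$.
Choose $c_k\in\CD(D)$ that converge to $o$ pointwise on $D$, and for each $p\in D$ choose $h_p\in\CD(D)$ with $h_p(o)=p$.
Then
\[d_\mu(h_pc_ka,\,h_qc_ka)\to\sqrt m\,|p-q|.\]
Indeed, the upper bound follows as above from a path in $\CD(D)$ that joins $h_p$ to $h_q$ and moves the image of $o$ along the geodesic $[pq]$.
The lower bound holds because $d_\mu$ is at least the $L^2$ distance between the maps.
Hence $D$ satisfies the four-point condition, and its curvature is nonpositive.
\qeds

\section{Convexity theorem}

Recall that the displacement function $x\mapsto|x-\tau x|$ of an isometry $\tau$ of a $\CAT(0)$ space is convex \cite[II.6.2]{BH}.

\parbf{Proof of \ref{thm:convex}.}
\parit{Closed curves.}
Let $f$ be the pull-tight function.
On $\tilde W^n(S)$ it equals the infimum of lengths, since this infimum is continuous there.
By lower semicontinuity and continuity of midpoints, it is sufficient to show that $f(m)\le L$, where $m$ is the midpoint of $x,y\in\tilde W^n(S)$ and $L>\tfrac12(f(x)+f(y))$.

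Add one more puncture, of mass $\eps^2$.
The fibers of the forgetful map $\tilde W^{n+1}(S)\to\tilde W^n(S)$ are universal covers of the punctured surface \cite{FN}.
Our curve defines a deck transformation $\tau$ that preserves each fiber, and $f$ is its translation length in the fiber.
Fix points $X$ and $Y$ over $x$ and $y$ that almost realize this length, and let $M$ be their midpoint.
By \ref{thm:surface}, we have $|M-\tau M|<\eps L$.
The forgetful map is $1$-Lipschitz, and $|X-Y|\to|x-y|$ as $\eps\to0$.
Therefore the projection of $M$ tends to $m$.

Move $M$ slightly into $\tilde W^{n+1}(S)$ and join it to $\tau M$ there by a smooth path shorter than $\eps L$.
The extra puncture traces a closed curve $c$ of length less than $L$.
The other punctures trace a loop in $\tilde W^n(S)$ and stay in the $\eta$-discs around the punctures of $m$, where $\eta\to0$ as $\eps\to0$.
By the injectivity proved above, this loop contracts within the discs.
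So it extends to a contractible loop $k_s$ of diffeomorphisms supported in them.
The curve $s\mapsto k_s^{-1}(c(s))$ represents our class at a configuration close to $m$, and it agrees with $c$ outside the discs.

Fix $r$ such that the concentric $r$-discs are embedded and disjoint.
Among the arcs of the curve outside the $\eta$-discs, at most $L/(r-\eta)$ leave the $r$-discs; homotope the other arcs into the $\eta$-discs.
Now shrink the contents of each $\eta$-disc almost to its center, extending the remaining arcs radially.
The configuration moves by $O(\eta)$, and the length of the curve becomes at most $L+O(\eta)$.
Hence $f(m)\le L$.

\parit{Energy.}
Let $(u_1,\dots,u_N)$ be a smooth isometric embedding of $S$ in $\RR^N$.
Let $\xi_k$ be the gradient of $u_k$ rotated by a right angle.
Then $|dh|^2=\sum|dh(\xi_k)|^2$.
The flow $a_k^s$ of $\xi_k$ preserves area, so right multiplication by $a_k^s$ is an isometry of $\CB(S,\mu)$.
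Consequently,
\[F_k(x)=\sup_{s>0}\tfrac1s\,d_\mu(x,xa_k^s)\]
is convex and lower semicontinuous.
For $h\in\CD(S)$, the path $ha_k^s$ has constant speed $\|dh(\xi_k)\|_{L^2}$, which bounds $F_k(h)$ from above.
Comparing $d_\mu$ with the $L^2$ distance as $s\to0$ gives the opposite inequality.
Thus $\sum F_k^2$ is the required extension.
\qeds

\section{Planar theorem}

Assume that $n\ge2$ and $\mu_1+\dots+\mu_n=1$.
The center of mass splits off as a Euclidean factor, so we work in
$V=\{z\in\CC^n:\sum\mu_iz_i=0\}$.
Let $W\subset V$ be the complement of the \emph{diagonals} $z_i=z_j$, and let $E(z)=z$ be the Euler field.
We write
\[\partial u(v)=\sum u_iv_i,\quad \partial^2u(v,v)=\sum u_{ij}v_iv_j,\quad \partial\bar\partial u(v,v')=\sum u_{i\bar j}v_i\bar v'_j,\]
and $Yu=\partial u(Y)$.
A dot denotes the derivative in the parameter $t$ at fixed $z$.

\parbf{Deformed cones.}
Let $P=\{p\in\CC^n:\sum p_i=0\}$ and $p\cdot z=\sum p_iz_i$.
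For $0<t\le1$, let $\nu_t$ be the probability measure on the unit sphere of $P$ with density proportional to $\prod|p_i|^{2t\mu_i-2}$.
Set
\[\phi(z)=\phi_t(z)=\int|p\cdot z|^{2-2t}\,d\nu_t(p).\]
This function is continuous and positive on $V\setminus\{0\}$, and $\phi(\lambda z)=|\lambda|^{2-2t}\phi(z)$.
For $n=2$ it is a multiple of $|z_1-z_2|^{2-2t}$, and the formulas below are immediate.

For $n\ge3$ and $z\in W$, the hyperplanes $p_i=0$ and $p\cdot z=0$ are in general position in the projectivization of $P$.
Indeed, $n-2$ of the first ones meet at a point $[e_i-e_j]$, where $p\cdot z\ne0$.
Taking the vanishing forms as local coordinates, we see that $\phi$ is smooth on $(0,1]\times W$ and that $|p\cdot z|^{-2t}$ is $\nu_t$-integrable for $t<1$.
Put $w=\frac{p\cdot v}{p\cdot z}$ and $d\hat\nu=|p\cdot z|^{2-2t}d\nu_t$.
For $t<1$ we get
\begin{equation}\label{eq:derivatives}
\begin{gathered}
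\partial\phi(v)=(1-t)\int w\,d\hat\nu,\qquad
\partial^2\phi(v,v)=-t(1-t)\int w^2\,d\hat\nu,\\
\partial\bar\partial\phi(v,v)=(1-t)^2\int|w|^2\,d\hat\nu.
\end{gathered}
\end{equation}
In particular, $g=g_t=\partial\bar\partial\phi$ is a K\"ahler metric on $W$.

\parit{Flatness.}
The measure on $P$ with density $|p\cdot z|^{2-2t}\prod|p_k|^{2t\mu_k-2}$ is $\CC^*$-invariant, and it induces a multiple of $\hat\nu$ on the projectivization.
The invariant field $\frac{p_ip_j}{p\cdot z}(\partial_{p_i}-\partial_{p_j})$ has divergence
\[t\,\frac{\mu_ip_j-\mu_jp_i}{p\cdot z}-t\,(z_i-z_j)\frac{p_ip_j}{(p\cdot z)^2}\]
with respect to this measure.
The field is tangent to each hyperplane $p_k=0$, so its flux through the $\eps$-tube around it is $O(\eps^{2t\mu_k})$.
The flux around $p\cdot z=0$ is $O(\eps^{2-2t})$.
Hence the divergence has zero integral; that is,
\[(z_i-z_j)\phi_{ij}=t(\mu_j\phi_i-\mu_i\phi_j).\]
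Since $\sum_j\phi_{ij}=0$, it follows that
\begin{equation}\label{eq:Gamma}
\partial^2\phi=\partial\phi\circ\Gamma,\qquad
\Gamma(v,v)=-t\sum_{i<j}\frac{(v_i-v_j)^2}{z_i-z_j}\,n_{ij},
\end{equation}
where $n_{ij}=\mu_je_i-\mu_ie_j\in V$.
Applying $\bar\partial$, we see that $\nabla=d+\Gamma$ is the Levi-Civita connection of $g$.
It is flat because $\Gamma$ is holomorphic.
Flatness is a polynomial identity in $t$, so it holds for all complex $t$.
Note that $\Gamma(E,v)=-tv$.

By \eqref{eq:Gamma}, the Riemannian Hessian of $\phi$ is $2g$.
Also, $g(v,E)=(1-t)\,\partial\phi(v)$.
Therefore $(W,g)$ is a Riemannian cone over $W/\RR_+$ with radius function $\sqrt\phi$.
Denote by $X_t$ the completion of its universal cover $\tilde W$.

\begin{thm}{Proposition}\label{prop:cones}
The cone $X_t$ is $\CAT(0)$ for all masses and all $0<t<1$.
\end{thm}

\parbf{Proof of \ref{thm:planar} modulo \ref{prop:cones}.}
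Let $t\to0$.
The integral of $\prod|p_k|^{2t\mu_k-2}$ over a small neighborhood of $[e_i-e_j]$ is asymptotic to a constant times $\prod_{k\ne i,j}(t\mu_k)^{-1}$; the constant does not depend on $i,j$.
Outside these neighborhoods, at most $n-3$ coordinates vanish at once.
So the remaining integral is $O(t^{3-n})$, even with the extra factor $|p\cdot z|^{-2t}$, locally uniformly in $z\in W$.
It follows that both $g_t(v,v)$ and $\int|p\cdot v|^2d\nu_t$ converge to the same positive multiple $g_0(v,v)$ of
\[\sum_{i<j}\mu_i\mu_j|v_i-v_j|^2=\sum\mu_i|v_i|^2.\]
The convergence of $g_t$ is locally uniform on $W$.
Moreover, by \eqref{eq:derivatives},
\[g_t(v,v)\ge(1-t)^2|z|^{-2t}\int|p\cdot v|^2d\nu_t,\]
so $g_t\ge(1-o(1))g_0$ uniformly on bounded subsets of $W$.
Thus the length metrics of $g_t$ on $\tilde W$ converge pointwise to that of $g_0$, and the four-point condition passes to the limit.
\qeds

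At the other end of the deformation we have $\phi_1\equiv1$.
Hence the functions
\[\psi=\frac{\log\phi}{1-t},\qquad \chi=\frac{\phi-1}{1-t}\]
are smooth on $(0,1]\times W$, they agree at $t=1$, and $\partial\psi=\partial\chi/\phi$.
We have $\psi(\lambda z)=\psi(z)+\log|\lambda|^2$ and
\begin{equation}\label{eq:collapse}
g/\phi=(1-t)\,\partial\bar\partial\psi+(1-t)^2|\partial\psi|^2.
\end{equation}
The form $\partial\bar\partial\psi$ is nonnegative, and its kernel is $\CC E$.
This holds for $t=1$ as well, because $\int|p\cdot z|^{-2t}|p\cdot v|^2d\nu_t$ grows like $1/(1-t)$ if $v\notin\CC z$.

\parbf{Collisions.}
Fix $z^*\in V\setminus\{0\}$.
Below, $I$ and $J$ denote clusters of $z^*$ with at least two punctures; each has fewer than $n$.
Let $V_J\subset V$ consist of the vectors supported in $J$, and let $V_0\subset V$ consist of the vectors that are constant on each cluster.
Then $V=V_0\oplus\bigoplus V_J$.
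Apply our construction to $J$, with normalized masses and parameter
\[t_J=t\sum_{j\in J}\mu_j<1.\]
We get a function $\phi^J$, a connection, and a metric on the complement of the diagonals in $V_J$.
Let $\nabla^0$ be the product of these connections and the trivial one on $V_0$.

For fixed $t$, the following product decomposition is known \cite{thurston,CHL,dBP}.
We include a proof because we need its dependence on $t$.

\begin{thm}{Lemma}\label{lem:chart}
Let $t_*\in(0,1]$.
For $t\le1$ near $t_*$, a fixed neighborhood of $z^*$ has holomorphic coordinates
$x=(x^0,(x^J))=z-z^*+O(|z-z^*|^2)$,
smooth in $t$, that preserve each diagonal and take $\nabla$ to $\nabla^0$.
In these coordinates,
\[\chi=q(x^0)+\sum_J C_J\,\phi^J(x^J),\]
where the quadratic polynomial $q$ and the numbers $C_J>0$ are continuous in $t$.
\end{thm}

\parbf{Proof.}
Let $y=z-z^*$.
By \eqref{eq:Gamma}, the difference $\nabla-\nabla^0$ is holomorphic near $y=0$.
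Consider the connection
\[D(A,K)=(\nabla A,\nabla K-A)\]
on pairs formed by an endomorphism field and a vector field.
It is flat, since $\nabla$ is flat and torsion-free.
Write $D=d+\Theta_0+\Theta_1$, where $\Theta_0$ comes from $\nabla^0$ and $\Theta_1$ is holomorphic.
The value $R=\Theta_0(y)$ on the radial field is constant.
Its eigenvalues have the form $0$, $\pm t_J$, or $t_I-t_J$; so $k+R$ is invertible for each integer $k\ge1$.

Let $A_0$ act as $1$ on $V_0$ and as $1-t_J$ on $V_J$.
Then $\Theta_0$ annihilates $s_0=(A_0,0)$.
The radial equation $D_ys=0$ has a regular singularity, and it has a unique convergent power series solution with $s(0)=s_0$.
The form $\theta=Ds$ satisfies $\theta(y)=0$ and $D\theta=0$.
Hence $(\mathcal L_y+R+\Theta_1(y))\theta=0$, where $\mathcal L$ is the Lie derivative.
The lowest homogeneous term of $\theta$ would have degree $k\ge1$ and lie in the kernel of $k+R$.
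Therefore $\theta=0$.

We have found a holomorphic field $K=y+O(|y|^2)$ with $\nabla\nabla K=0$; its flow preserves $\nabla$.
By Poincar\'e's linearization theorem, $K$ is the radial field in some coordinates $x=y+O(|y|^2)$.
Both steps are holomorphic in $t$.
In these coordinates $\nabla$ is invariant under dilations, so it equals its blow-up $\nabla^0$.
The poles of the two connections are the diagonals, so the diagonals are preserved.

Now let $t<1$.
The loop that rotates $x^J$ once has holonomy $e^{2\pi it_J}\ne1$ on $V_J$ and trivial holonomy on the other factors.
Hence $g$ is a product of parallel metrics on the factors.

We claim that a parallel metric on $V_J$ is unique up to scale.
We may assume $|J|\ge3$.
The ratio of two such metrics is a parallel endomorphism $A$.
In the coordinates just constructed at a generic point of a diagonal $z_i=z_j$, it commutes with the holonomy.
So it extends holomorphically to this point and has $n_{ij}$ as an eigenvector.
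By Hartogs' theorem, $A$ extends to the origin; being invariant under dilations, it is constant.
Since $n_{ij},n_{jk},n_{ik}$ are linearly dependent, all the eigenvalues agree, and the claim follows.

Thus, for suitable $C_J>0$, the Hessian of $\chi-\sum C_J\phi^J$ is a constant form on $V_0$.
The differential of this function along $V_J$ is parallel, so the holonomy forces it to vanish.
This proves the formula for $t<1$.
Since $\chi$ is smooth, $C_J$ and $q$ extend continuously to $t=1$.
There $C_J\ne0$, because the kernel of $\partial\bar\partial\chi$ is $\CC E$ and $E(z^*)\notin V_J$.
\qeds

Let $L_I\subset V$ be the subspace where all punctures in $I$ coincide, and let $\rho_I$ be the Euclidean distance to $L_I$.
Denote by $E_I$ the Euler field of the factor $V_I$ in the above coordinates; it depends on $t$.

\begin{thm}{Lemma}\label{lem:euler}
Near $L_I$, the fields $E_I$ defined by different charts agree and are invariant under $\CC^*$.
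The function $E_I\psi$ is real, and near $(t_*,z^*)$ we have
\[C^{-1}\rho_I^{2-2t_I}\le E_I\psi\le C\rho_I^{2-2t_I},\qquad |\dot E_I\psi|\le C\,E_I\psi\]
for some constant $C$.
\end{thm}

\parbf{Proof.}
The residues of $\nabla$ and $\nabla^0$ along the diagonal $z_i=z_j$ both have image $\CC n_{ij}$.
So along $L_I$ the differential of the chart preserves the span $V_I$ of the $n_{ij}$ with $i,j\in I$.
Thus $E_I$ vanishes on $L_I$, and its differential there is the projection to $V_I$ along $L_I$, for every $t$.
Also, $\nabla\nabla E_I=0$.
By the lowest-term argument above, a holomorphic solution of this equation that vanishes to second order is zero.
The first statement follows.
We also see that $\dot E_I$ is tangent to the diagonals and vanishes to second order along $L_I$.

Since $E_I\psi=(1-t_I)C_I\phi^I/\phi$, it remains to bound $\dot E_I\chi$.
Denote by $Y^J_k$ the field $\sum_{j\in J}z_j^ke_j$ on $V_J$, taken modulo common translations.
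A holomorphic field tangent to the diagonals can be written uniquely as
\[Y^0+\sum_J\sum_{k=1}^{|J|-1}f_{J,k}Y^J_k,\]
with $Y^0$ tangent to $V_0$ and with holomorphic coefficients.
Indeed, the numerators in Cramer's rule vanish on the diagonals, so they are divisible by the Vandermonde determinant.

Next,
\[|Y^J_k\phi^J|\le C|x^J|^{k+1-2t_J},\]
locally uniformly in $t_J\in(0,1)$.
By homogeneity, it is enough to prove boundedness near each point of the unit sphere of $V_J$.
This follows by induction on $|J|$ from \ref{lem:chart} and the above expansion, both applied at that point.

Expand $\dot E_I$ in this way.
The field $Y^0$ and the coefficients $f_{J,k}$ with $J\ne I$ are $O(|x^I|^2)$, and the $f_{I,k}$ are bounded.
Hence $\dot E_I\chi=O(|x^I|^{2-2t_I})$.
\qeds

\parbf{Shrinking flow.}
Following J\"urgen Moser's trick \cite{moser}, define a time-dependent field $Z$ on $W$ by
\[g(v,Z)=-\tfrac12\,\partial u(v),\qquad u=\dot\phi+\frac{\phi}{1-t}.\]

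\begin{thm}{Lemma}\label{lem:flow}
The flow of $Z$ is defined for all $0<t<1$.
It preserves $\phi$ and descends to a flow on $W/\RR_+$ that extends smoothly to $t=1$.
A tangent vector $v$ carried by the flow satisfies
\[-\tfrac{2}{1-t}\,g(v,v)\le\tfrac{d}{dt}\,g(v,v)\le0.\]
\end{thm}

\parbf{Proof.}
\parit{Lengths.}
In flat unitary coordinates for $g$ at a given time, $Z$ has components $-\tfrac12u_{\bar k}$.
Hence
\[\tfrac{d}{dt}\,g(v,v)=\dot g(v,v)-\partial\bar\partial u(v,v)-\Re\nabla\partial u(v,v).\]
By \eqref{eq:Gamma}, $\nabla\partial\phi=0$.
Since $\Gamma$ is linear in $t$, differentiating \eqref{eq:Gamma} gives $\nabla\partial\dot\phi=\tfrac1t\partial^2\phi$.
Now \eqref{eq:derivatives} yields
\[\tfrac{d}{dt}\,g(v,v)=-\frac{g(v,v)}{1-t}-\frac{\Re\partial^2\phi(v,v)}{t}
=-2(1-t)\int(\Im w)^2\,d\hat\nu,\]
which proves both inequalities.

\parit{Radius.}
From $E\phi=(1-t)\phi$ we get $Eu=(1-t)\dot\phi$.
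Therefore, along the flow,
\[\tfrac{d}{dt}\phi=\dot\phi+2\Re Z\phi=\dot\phi-\frac{\Re Eu}{1-t}=0.\]
Further, $u=(1-t)\phi\dot\psi$ plus a function of $\phi$ and $t$, and $\dot\psi$ is $\CC^*$-invariant.
By \eqref{eq:collapse}, $Z$ differs by a real multiple of $E$ from the field $Z'$ defined by
\[Z'\psi=0,\qquad\partial\bar\partial\psi(v,Z')=-\tfrac12\,\partial\dot\psi(v).\]
The field $Z'$ is $\CC^*$-invariant and smooth for $0<t\le1$.

\parit{No collisions.}
It remains to show that a trajectory in $W/\RR_+$ stays in a compact set as $t$ approaches any $t_*\in(0,1]$.
Suppose not.
Then its limit set $\Omega$ in the unit sphere of $V$ meets a diagonal.
Choose a maximal set $I$ with $|I|\ge2$ such that $\Omega\cap L_I\ne\varnothing$.
Then $I$ is a cluster at every point of the compact set $\Omega\cap L_I$.
So \ref{lem:euler} holds with one constant in a neighborhood $U$ of this set.
There is $\delta>0$ such that, for $t$ near $t_*$, the trajectory lies in $U$ whenever $\rho_I\le\delta$.

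Since $E_I\phi$ is real and $E_I$ is holomorphic, along the flow we have
\[\tfrac{d}{dt}E_I\phi=\Re\bigl(E_I\dot\phi+\dot E_I\phi+2g(E_I,Z)\bigr)
=\Re\dot E_I\phi-\frac{E_I\phi}{1-t}.\]
As $\phi$ is preserved, this means that $\tfrac{d}{dt}E_I\psi=\Re\dot E_I\psi$.
By \ref{lem:euler}, the derivative of $\log E_I\psi$ is bounded while $\rho_I\le\delta$.
Therefore $\rho_I$ stays away from zero, which is a contradiction.
\qeds

\parbf{Straightening.}
Let $X$ be a complete Euclidean cone over a length space, and let $|x|$ denote the distance to its tip.
The \emph{defect} of a path from $x$ to $y$ is $|x|+|y|$ minus its length.
Call a path \emph{short} if its defect is positive.
A homotopy with fixed ends is \emph{short} if the defects of its paths have a positive lower bound.

\begin{thm}{Lemma}\label{lem:straight}
Suppose that for some $\lambda>0$ all closed balls $\bar B(x,\lambda|x|)$ are $\CAT(0)$.
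Then each short path can be deformed to a local geodesic, called its straightening, through paths that have the same ends and are no longer than it.
The straightening of a short local geodesic is itself.
Among paths with fixed ends and defect at least $\delta>0$, the straightening is locally constant in the uniform topology.
\end{thm}

\parbf{Proof.}
We use the standard deformation lemma; see \cite[II.4.3]{BH} and \cite[Section~2]{allcock}.
\emph{Suppose the closed $2r$-balls centered on a local geodesic $\gamma$ are complete and $\CAT(0)$.
If its ends are moved by less than $r$, then they are joined by a unique local geodesic that is $r$-close to $\gamma$.
It depends continuously on the ends, and its length exceeds that of $\gamma$ by at most the sum of the two displacements.}

Let $\alpha\colon[0,1]\to X$ have defect at least $\delta$.
Then so does each $\alpha|_{[0,s]}$.
Any path with such defect stays at distance at least $\delta/2$ from the tip, so one $r$ serves for all of them.
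Applying the deformation lemma finitely many times, we get a continuous family of local geodesics $\gamma_s$ from $\alpha(0)$ to $\alpha(s)$.
Here $\gamma_0$ is constant, and $\gamma_s$ is no longer than $\alpha|_{[0,s]}$.
By local uniqueness, there is only one such family.
The concatenations of $\gamma_s$ with $\alpha|_{[s,1]}$ deform $\alpha$ to $\gamma_1$.

If $\alpha$ is a local geodesic, then $\gamma_s=\alpha|_{[0,s]}$.
If $\alpha'$ is close to $\alpha$ and has the same ends, then its family is obtained by moving the end of $\gamma_s$ to $\alpha'(s)$; so it also ends with $\gamma_1$.
\qeds

In particular, suppose two paths of defect at least $\delta$ are joined by a short homotopy.
Then they have the same straightening, and so they are homotopic \emph{through paths of defect at least $\delta$}.

\parbf{Proof of \ref{prop:cones}.}
We use induction on $n$.
For $n=2$, the space $X_t$ is the cone over the real line, which is $\CAT(0)$.

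\parit{Away from the tip.}
The local fundamental group at $z^*\ne0$ is the product of the pure braid groups of its clusters.
Forgetting strings shows that it injects into $\pi_1W$.
By \ref{lem:chart}, over a neighborhood of $z^*$ the space $X_t$ is therefore locally isometric to a product of a Euclidean space and cones with fewer strings.
This product is $\CAT(0)$ by the induction hypothesis.
Finitely many charts cover the set $\phi=1$ in $V$.
Hence each $X_t$ satisfies the assumption of \ref{lem:straight}.

\parit{Going forward.}
Fix $t_0\in(0,1)$.
Suppose that $X_{t_0}$ contains two distinct short local geodesics with common ends $x$ and $y$.
By the deformation lemma, we may assume that $x,y\in\tilde W$.
Approximate the geodesics by smooth paths $\alpha_0,\alpha_1$ in $\tilde W$ of defect at least some $\delta>0$.
By \ref{lem:straight}, close approximations have distinct straightenings.

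Write $\tilde W=\RR_+\times(\tilde W/\RR_+)$, using the radius function.
The second factor is simply connected.
So there is a smooth homotopy $\alpha_s$ with fixed ends whose radial component is affine in $s$.
The total variation of the radius along each $\alpha_s$ is at most $|x|+|y|-\delta$.

Carry this homotopy by the flow.
The radial components do not change.
The angular components converge smoothly as $t\to1$, and by \eqref{eq:collapse} their lengths tend to zero uniformly in $s$.
Thus the homotopy becomes short at some time $t_1<1$.

\parit{Coming back.}
Use the flow to identify the spaces $X_t$ for $t_0\le t\le t_1$.
By \ref{lem:flow}, these identifications are bi-Lipschitz and preserve the radius, and $\alpha_0,\alpha_1$ have defect at least $\delta$ at all these times.
Decreasing $t$ by $\tau$ multiplies lengths by at most $e^{\tau/(1-t_1)}$.

Suppose $\alpha_0$ and $\alpha_1$ are joined by a short homotopy in $X_t$.
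Then they are homotopic in $X_t$ through paths of length at most $|x|+|y|-\delta$.
The latter homotopy is short in $X_{t-\tau}$ provided that
\[e^{\tau/(1-t_1)}(|x|+|y|-\delta)<|x|+|y|.\]
This condition on $\tau$ does not depend on $t$.
After finitely many steps we get a short homotopy in $X_{t_0}$.
So the straightenings of $\alpha_0$ and $\alpha_1$ coincide, which is a contradiction.

\parit{Conclusion.}
All short paths in $X_{t_0}$ with given ends therefore straighten to the same local geodesic.
It is the unique shortest path, and by the deformation lemma it depends continuously on its ends.
In the link of $X_{t_0}$, this means that points at distance less than $\pi$ are joined by unique geodesics that vary continuously.
The link is locally $\CAT(1)$, so it is $\CAT(1)$ by Alexandrov's patchwork \cite[II.4.9]{BH}.
Hence $X_{t_0}$ is $\CAT(0)$ \cite[II.3.14]{BH}.
\qeds

\section{Postscript}

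Since the surface theorem holds for all masses, it also gives information about the strings one at a time.
If a braid can be performed with two different lists of energies, then it can be performed with their average, up to an arbitrarily small error.

\begin{thm}{Observation}
Let $S$ be nonpositively curved and $x,y\in\tilde W^n(S)$.
Consider the vectors $e\in\RR^n$ such that, along some path $[0,1]\to\tilde W^n(S)$ from $x$ to $y$, the $i$-th puncture has energy at most $e_i$ for each $i$.
The closure $\mathcal R$ of the set of these vectors is convex.
\end{thm}

\parbf{Proof.}
Choose positive masses $\mu_i$.
By \ref{thm:surface}, every sequence of paths that minimizes the total energy converges uniformly to the unique geodesic.
The energy of each puncture is lower semicontinuous and their weighted sum converges, so each of them converges.
Thus $\sum\mu_ie_i$ has a unique minimum point on $\mathcal R$, and hence on its convex hull $\mathcal C$.

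The hull is closed, because $\mathcal R$ lies in the positive orthant and is stable under increasing coordinates.
Given $e\in\mathcal C$ and $N>0$, minimize $\sum\exp(N(e'_i-e_i))$ over $e'\in\mathcal C$.
The minimum point also minimizes a linear function with positive coefficients, so it lies in $\mathcal R$.
It satisfies $e'_i\le e_i+(\log n)/N$.
Letting $N\to\infty$, we get $e\in\mathcal R$.
\qeds

\parbf{Other arrangements.}
Panov and Petrunin also conjectured a criterion for an arbitrary complex hyperplane arrangement: its universal branched cover should be $\CAT(0)$ exactly when an angle condition holds in complex codimension two \cite[Section~2]{PP16}.
This note does not settle that conjecture.
Our proof needs a family of flat metrics with decreasing cone angles, and we do not know how to obtain one from the angle condition.

\end{document}
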